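\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}\newcommand{\la}{\lessapprox}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}

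\begin{document}
\title[Almost global stability for perturbations of KdV]{Almost global stability
of typical large solutions of KdV under quasi-linear Hamiltonian perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the KdV equation on the circle under a real analytic, quasi-linear,
Hamiltonian perturbation of size $\e$. The initial datum is a Gaussian Fourier
series which does not depend on $\e$, so it is not small and all its spectral
gaps are open. We prove that, for any $N$, if the series is regular enough then
with probability tending to one the solution exists for $|t|\le\e^{-N}$ and stays
$\e^{1-}$-close to a linear flow on the infinite dimensional KdV torus of its
datum. For such data the known time scale was $\e^{-1}$, even for semi-linear
perturbations. The proof couples a reduction to constant coefficients with a
normal form in which the modes are activated by decreasing amplitude.
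\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The long time behaviour of \emph{small} solutions of quasi-linear dispersive
equations on the circle is now rather well understood. The main tool is the
\emph{reduction to constant coefficients}. It was devised for linearized
equations by Plotnikov-Toland \cite{PT}, developed for KdV by
Baldi-Berti-Montalto \cite{BBM}, and brought to the non-linear level by
Berti-Delort \cite{BD}. Feola-Iandoli \cite{FI} gave it the form of a non-linear
Egorov theorem. If the dispersion is super-linear, then a diffeomorphism of the
circle which depends on the solution, followed by corrections of lower order,
removes the variable $x$ from the symbol of the equation up to smoothing terms.
No non-resonance condition is needed for this. A normal form then shows, for
almost every value of an external parameter, that data of size $\e$ live for a
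time $\e^{-N}$.

Here we use this reduction for a problem of another kind, the stability of
\emph{large} solutions of an integrable PDE. The phase space of the periodic KdV
equation is foliated by invariant tori, most of which have infinite dimension.
If the Hamiltonian is perturbed by a term of size $\e$, for how long does a
typical solution stay close to its torus? In finite dimension this is answered
by the theorems of KAM and Nekhoroshev. We refer to Huang-Kuksin \cite{HK} for a
survey of the problem for KdV. The available results are of three types.

The first concerns the \emph{finite gap} tori, which have finite dimension. Most
of them persist, by Kuksin \cite{Ku} and Kappeler-P\"oschel \cite{KP} for
semi-linear perturbations, and by \cite{BBM} and Berti-Kappeler-Montalto
\cite{BKM} for quasi-linear ones. Kappeler-Montalto \cite{KMo} proved that data
$\e$-close to most finite gap tori are stable for a time $\e^{-2}$ under
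semi-linear perturbations. The recent paper of Huang \cite{Hu2} also deals with
the actions near finite gap tori, and so does the Nekhoroshev theorem of
Bambusi-G\'erard \cite{BGe} for some perturbations of the Benjamin-Ono equation.
The second type concerns \emph{small} typical data of semi-linear equations.
After Bourgain \cite{Bo2} and Bernier-Faou-Gr\'ebert \cite{BFG}, times $\e^{-N}$
were reached by Bernier-Gr\'ebert \cite{BGr} for generalized KdV equations. The
third type is the \emph{averaging} theorem of Huang \cite{Hu1}, see also
\cite{HK}. It does apply to typical data of size one, under conditions on the
perturbation, but it stops at times of order $\e^{-1}$.

Our aim is to reach every time scale $\e^{-N}$ for typical data of size one, and
to do so for perturbations which contain as many derivatives as KdV itself.

\subsection{Introduction to the stability theorem}
Let $\T=\R/\Z$. We denote by $H^k$ the Sobolev space of real functions on $\T$
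with zero average, with norm $\|u\|_k=\|\pa_x^ku\|_{L^2}$. We consider
\begin{equation}\label{eq}
\pa_tu=\pa_x\nabla H_\e(u),\qquad
H_\e(u)=\int_\T\Big(\frac12u_x^2+u^3+\e f(x,u,u_x)\Big)dx,
\end{equation}
where $f(x,u,p)$ is real analytic on $\T\times\R^2$. Explicitly,
\[
u_t=-u_{xxx}+6uu_x+\e\,\pa_x\big[f_u(x,u,u_x)-\pa_x\big(f_p(x,u,u_x)\big)\big].
\]
Let $h^k$ be the space of complex sequences $(z_n)_{n\ge1}$ with
$|z|_k^2:=\sum n^{2k+1}|z_n|^2<\infty$. The Birkhoff map $\Phi:H^k\to h^k$,
recalled in Section \ref{sec:birk}, is a diffeomorphism with inverse $\Psi$. It
turns KdV into $\dot z_n=\ii\omega_n(I)z_n$, where $I_n=|z_n|^2$ are the
\emph{actions}. Given $\mathtt a>0$ and an integer $s$, let $\mu_s$ be the law of
\begin{equation}\label{data}
u_0(x)=\mathtt a\sum_{n\ge1}n^{-s}
\big(\mathtt g_ne^{2\pi\ii nx}+\overline{\mathtt g_n}e^{-2\pi\ii nx}\big),
\end{equation}
where the $\mathtt g_n$ are independent standard complex Gaussians. This is a
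probability measure on $H^{s-1}$ which charges every non-empty open set.

\begin{theorem}[{\bf Almost global stability of typical large solutions}]\label{main}
Let $N\ge1$ and $\sigma\ge2$ be integers and let $0<\eta<1$. There is
$s_*=s_*(N,\sigma,\eta)$ such that, for any integer $s\ge s_*$, any $\mathtt a>0$
and any real analytic $f$, there are Borel sets $\mathcal G_\e\subset H^{s-1}$ with
\[
\lim_{\e\to0^+}\mu_s(\mathcal G_\e)=1
\]
and with the following property. If $u_0\in\mathcal G_\e$, then \eqref{eq} has a
unique solution $u\in C^0([-\e^{-N},\e^{-N}];H^{s-1})$ with $u(0)=u_0$. Moreover,
setting $z^0=\Phi(u_0)$, there are real numbers $\tilde\omega_n$ with
$|\tilde\omega_n-\omega_n(I(z^0))|\le\e^{1-\eta}$ such that
$\tilde z(t):=(e^{\ii t\tilde\omega_n}z^0_n)_{n\ge1}$ satisfies
\begin{equation}\label{shadow}
|\Phi(u(t))-\tilde z(t)|_\sigma+\|u(t)-\Psi(\tilde z(t))\|_\sigma\le\e^{1-\eta},
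\qquad|t|\le\e^{-N}.
\end{equation}
\end{theorem}

We add three remarks.
\begin{itemize}
\item By \eqref{shadow} all the KdV actions are conserved up to
$O(\e^{1-\eta})$ for a time $\e^{-N}$. There is no external parameter and no
genericity assumption on $f$. As far as we know the result is new even when $f$
does not depend on $u_x$.
\item The statement remains true if $\mu_s$ is conditioned on any ball of
$H^{s-1}$, and $s_*$ does not depend on the size of the data.
\item The theorem does not cover all data and gives no rate for
$\mu_s(\mathcal G_\e)\to1$. The norm in \eqref{shadow} is weaker than the
regularity of the datum. In particular it does not contain the result of
\cite{KMo}, which concerns all data in a thin neighbourhood of a finite gap torus.
\end{itemize}

\subsection{Ideas of the proof}
We cut the Birkhoff coordinates at $K=\e^{-\delta}$, with $\delta$ so small that
powers of $K$ are harmless. Separate treatments of low and high modes are used for
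small solutions of semi-linear equations in \cite{BBGI}.

\smallskip\noindent{\bf Low modes.}
The only parameters are the actions, whose sizes range from $1$ down to a large
power of $\e$. A mode with a tiny action cannot move a small divisor by much. We
therefore go through a finite sequence of scales $r_0>r_1>\dots$. At scale $r$ a
mode is \emph{active} if its typical action is much larger than $r$, and the
non-integrable part of the Hamiltonian has size $\theta r^2$, with $\theta\ll1$.
When $r$ decreases, a monomial with at least four inactive factors keeps this
size by homogeneity. Every other monomial is either non-resonant for an
arithmetic reason, or has a divisor which is moved by the active actions. Thus one
Lie transform per scale is enough. The use of actions as parameters comes from
\cite{Bo2,BFG}. Exciting modes one scale after another recalls P\"oschel's
construction of almost periodic solutions \cite{Po2}, and weighted lengths of
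Fourier indices are borrowed from \cite{Po1}.

\smallskip\noindent{\bf High modes.}
The normal form locates the low modes up to an error $\e^{12N}$, but only if the
modes above $K$ are far smaller than this. That requires a bound in a Sobolev
space whose index is much larger than $N/\delta$, and the normal form cannot
recover such a bound. The circle is broken by the idea of \cite{FI}. From the
reduction to constant coefficients we deduce that, for every large $d$,
\begin{equation}\label{gain}
\sup_{[0,T]}\|u\|_{20d}\le R\quad\Longrightarrow\quad
\|u(t)\|_{21d}^2\lesssim1+\|u(0)\|_{21d}^2+t .
\end{equation}
Here the gain of derivatives is \emph{proportional} to the regularity, and $u$ is
not small. By interpolation, an $L^2$ error of size $\e^{11N}$ is then enough to
recover the bound in $H^{20d}$, \emph{however large $d$ is}. Interpolation against
a high norm with controlled growth is familiar from Bourgain's work on linear
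equations \cite{Bo1}. In contrast with \cite{FI} we do not build a change of
coordinates of the phase space. We perform the reduction on formal
pseudo-differential series, as in the dressing method of soliton theory \cite{Di},
and the Hamiltonian structure turns it into an energy.

\subsection{Plan of the paper}
Section \ref{sec:birk} collects the results we quote and their consequences for
$\mu_s$. In Section \ref{sec:main} we state the energy estimate and the normal
form theorem, and deduce Theorem \ref{main}. The energy estimate is proved in
Section \ref{sec:conj}. Section \ref{sec:class} introduces the Hamiltonians used
in the normal form, which is carried out in Section \ref{sec:nf}.

\section{Birkhoff coordinates and Gaussian measures}\label{sec:birk}
We write $\|\cdot\|$ for the norm of $\ell^2$ and of operators on $\ell^2$, and
$\ell^1_+$ for the cone of non-negative summable sequences.

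\subsection{Known results}
Item (i) below is from \cite{KP}, and item (ii) is due to Kappeler-Schaad-Topalov
\cite{KST}. In item (iii) the analyticity is due to
Kappeler-Maspero-Molnar-Topalov \cite{KMMT} and the compactness to
Kappeler-Molnar \cite{KM}.

\begin{theorem}[{\bf Birkhoff coordinates}]\label{birk}
There is a map $\Phi:H^0\to h^0$ with the following properties.

$(i)$ For every integer $k\ge0$ it is a real analytic diffeomorphism from $H^k$
onto $h^k$. With $\Psi=\Phi^{-1}$, it carries $u_t=\pa_x\nabla G$ to
$\dot z_n=\ii\pa_{\bar z_n}(G\circ\Psi)$. One has
$\frac12\int u^2=\sum2\pi nI_n$ and, on $h^1$,
\[
H_0\circ\Psi=\sum_{n\ge1}(2\pi n)^3I_n+H^\star(I).
\]

$(ii)$ One has $d\Phi(0)u=((2\pi n)^{-1/2}\hat u_n)_{n\ge1}$, and $\Phi-d\Phi(0)$
is real analytic from $H^k$ to $h^{k+1}$ for every integer $k\ge0$.

$(iii)$ The function $H^\star$ extends real analytically to a neighbourhood of
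$\ell^1_+$ in $\ell^2$. Its Hessian $\cA(I)$ satisfies $\cA(0)=-6\,{\rm Id}$, and
$\cA(I)+6\,{\rm Id}$ is compact on $\ell^2$ for every $I\in\ell^1_+$.
\end{theorem}

Thus $\omega_n=(2\pi n)^3+\pa_{I_n}H^\star$. Since $\frac12\int u^2$ generates
the translations,
\begin{equation}\label{transl}
\Phi(u(\cdot+\xi))=\big(e^{2\pi\ii n\xi}\Phi_n(u)\big)_{n\ge1}.
\end{equation}
We also use the local theory of Iandoli \cite{Ia} for the equation
\begin{equation}\label{eqF}
u_t=X(u):=\pa_x\big[F_u(x,u,u_x)-\pa_x\big(F_p(x,u,u_x)\big)\big],\qquad
F\in C^\infty(\T\times\R^2),\quad\tfrac12\le F_{pp}\le2 .
\end{equation}

\begin{theorem}[{\bf Local existence}]\label{lwp}
If $k\ge5$ and $u_0\in H^k$, then \eqref{eqF} has a unique solution
$u\in C^0([0,T];H^k)\cap C^1([0,T];H^{k-3})$ with datum $u_0$, where $T>0$ depends
only on $F$, $k$ and a bound for $\|u_0\|_k$.
\end{theorem}

\subsection{The law of the Birkhoff coordinates}
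Let $s\ge10$ and $\rho_n=\mathtt a(2\pi)^{-1/2}n^{-s-1/2}$. Let $\PP$ be the law
of $(\rho_n\mathtt g_n)_{n\ge1}$, that is, the image of $\mu_s$ under $d\Phi(0)$.

\begin{lemma}\label{equiv}
The image of $\mu_s$ under $\Phi$ is equivalent to $\PP$.
\end{lemma}
\begin{proof}
We use the following case of Ramer's theorem \cite{Ra}. Let $\mu$ be a centred
Gaussian measure on a separable Hilbert space $E$, with dense Cameron-Martin space
$E_0$. Let ${\rm Id}+G$ be a homeomorphism of $E$, with $G:E\to E_0$ of class
$C^1$. Assume that $dG(u)|_{E_0}$ is Hilbert-Schmidt, continuously in $u$, and
that ${\rm Id}+dG(u)$ is invertible on $E_0$. Then the image of $\mu$ under
${\rm Id}+G$ is equivalent to $\mu$.

Take $E=H^{s-1}$, $E_0=H^s$ and ${\rm Id}+G=d\Phi(0)^{-1}\Phi$. By Theorem
\ref{birk} this is a diffeomorphism of $E$, and $G:E\to E_0$ is analytic. The
inclusion $E_0\subset E$ is Hilbert-Schmidt, hence so is $dG(u)|_{E_0}$,
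continuously in $u$. Finally ${\rm Id}+dG(u)$ is injective, and therefore
invertible on $E_0$ by the Fredholm alternative.
\end{proof}

\begin{definition}[{\bf Cells}]\label{cell}
Let $I^0\in\ell^1_+$ be such that $\cA(I^0)$ is invertible, and set
$c_0=\|\cA(I^0)^{-1}\|^{-1}$. Let $U$ be an open ball of $\ell^2$ centred at
$I^0$, on which $H^\star$ is analytic and
\[
\|\cA(I)-\cA(I^0)\|\le c_0/32,\qquad\|\nabla H^\star(I)-\nabla H^\star(I^0)\|\le1 .
\]
Let $U'$ be the concentric ball of half the radius and let $R\ge1$. A \emph{cell}
is a set of the form
\[
\cO=\{z:\ |z_n|\le Rn\rho_n\ \text{ for all }n,\quad I(z)\in U'\}.
\]
\end{definition}

\begin{lemma}[{\bf Almost sure twist}]\label{cover}
Countably many cells cover a set of full $\PP$-measure.
\end{lemma}
\begin{proof}
Almost surely $\sup_n|\mathtt g_n|/n<\infty$. Since $\ell^2$ is separable, it is
enough to show that $\cA(I(z))$ is almost surely invertible. Choose $b>0$ such
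that $\cA(I)$ is invertible for $\|I\|<b$. Fix $k$ and a tail
$I''=(I_n)_{n>k}\in\ell^1_+$ with $\|I''\|<b$. For $I'\in[0,\infty)^k$, the map
$t\mapsto\cA(tI',I'')$, $t\ge0$, is an analytic family of compact perturbations of
$-6\,{\rm Id}$ which is invertible at $t=0$. By the analytic Fredholm theorem it is
invertible outside a discrete set. Hence $\cA(I',I'')$ is invertible for Lebesgue
almost every $I'$. By Fubini, $\cA(I(z))$ is almost surely invertible on the event
$\|(I_n)_{n>k}\|<b$. The union of these events over $k$ has full measure.
\end{proof}

\section{Main results and application to KdV}\label{sec:main}
\subsection{A smoothing energy estimate}
\begin{theorem}[{\bf Energy estimate}]\label{energy}
Let $d\ge5$ and $k\ge210d$ be integers and let $T<\infty$. Let
$u\in C^0([0,T);H^k)$ solve \eqref{eqF}, with $\|u(t)\|_{20d}\le R_0$ on $[0,T)$.

$(i)$ One has $\|u(t)\|_{21d}^2\le C(1+\|u(0)\|_{21d}^2+t)$ on $[0,T)$. The
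constant depends only on $d$, $R_0$ and bounds for finitely many derivatives of
$F$ on a bounded set.

$(ii)$ The solution extends beyond $T$ in $H^k$.
\end{theorem}

The same holds for negative times, because the change $(t,x)\mapsto(-t,-x)$
preserves the class of equations \eqref{eqF}.

\subsection{Normal form for the low modes}
Let $K=\lfloor\e^{-\delta}\rfloor$. We identify $\C^K$ with the sequences supported
in $\{1,\dots,K\}$, and write $\Pi$ for the projection onto it and $|\cdot|$ for
its sup norm. Let $\cH$ be the restriction of $H_\e\circ\Psi$ to $\C^K$. For a real
function $g$ on $\C^K$ we set $X_g=(\ii\pa_{\bar z_n}g)_{n\le K}$.

\begin{theorem}[{\bf Stability of the low modes}]\label{low}
Let $N\ge1$ and $q\ge8$ be integers and set $\kappa=\e^{1/q}$. There are $A\ge12N$
and $\delta_0>0$, depending only on $N$ and $q$, with the following property. Let
$0<\delta\le\delta_0$ and $s\ge10+1/\delta$, and let $\cO$ be a cell. For $\e$
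small enough there is a Borel set $\cO_\e\subset\cO$ with
$\PP(\cO\setminus\cO_\e)\le\kappa^{1/2}$, and for each $z^0\in\cO_\e$ there are
real numbers $\tilde\omega_n$, $n\le K$, with
$|\tilde\omega_n-\omega_n(I(z^0))|\le\e\kappa^{-7}$, such that the following holds.

Let $\zeta$ be a $C^1$ curve in $\C^K$, defined on a subinterval of
$[-\e^{-N},\e^{-N}]$ containing $0$, with
\begin{equation}\label{forced}
\zeta(0)=\Pi z^0,\qquad|\dot\zeta-X_{\cH}(\zeta)|\le\e^A .
\end{equation}
Then on this interval, for all $n\le K$,
\begin{equation}\label{lowest}
|\zeta_n(t)|\le2Rn(\rho_n+\e^{12N}),\qquad
|\zeta_n(t)-e^{\ii t\tilde\omega_n}z_n^0|\le\e\kappa^{-7}.
\end{equation}
\end{theorem}

\subsection{Application to the perturbed KdV equation}
\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Choose an integer $q\ge8/\eta$, and take $A,\delta_0$ from Theorem \ref{low}. Then
choose, in this order,
\[
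\delta=\min\Big\{\delta_0,\frac1{2q(\sigma+1)}\Big\},\qquad
d\ge5\ \text{ with }\ \delta(20d-1-\sigma)\ge A+1,\qquad s_*=210d+10 .
\]
Then $s_*\ge10+1/\delta$ and $K^3\le K^{\sigma+1}\le\kappa^{-1/2}$. By Lemmata
\ref{equiv} and \ref{cover} it is enough to fix a cell $\cO$ and to prove the
conclusion for $u_0=\Psi(z^0)$, with $z^0\in\cO_\e$ and $\e$ small. We consider
$t\ge0$.

The set $\cK=\{z:|z_n|\le2Rn\rho_n\ \forall n\}$ is compact in $h^{s-2}$, so that
$R_1:=\sup_{z\in\cK}\|\Psi(z)\|_{s-2}$ is finite. Multiply $f$ by a smooth
compactly supported function of $(u,p)$, equal to one on the values of $(u,u_x)$
for $\|u\|_2\le R_1+2$. For small $\e$ we get an equation of the form \eqref{eqF},
with bounds uniform in $\e$, which coincides with \eqref{eq} on that ball. Let $u$
be its solution in $H^{s-1}$, and assume that for some $T\le\e^{-N}$
\begin{equation}\label{boot}
\|u(t)\|_{20d}\le R_1+1,\qquad0\le t<T .
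\end{equation}

\emph{Low modes.} The ball in \eqref{boot} is compact in $H^{20d-1}$. Hence
$z(t)=\Phi(u(t))$ lies in a closed ball $\mathbf B\supset\cK$ of $h^{20d-1}$,
centred at $0$ and independent of $\e$ and $T$. In particular
\begin{equation}\label{tail}
|z(t)-\Pi z(t)|_\sigma\le CK^{\sigma+1-20d}\le C\e^{A+1}.
\end{equation}
The ball $\mathbf B$ is convex, and it is compact in $h^0$, $h^2$ and $h^\sigma$.
So on $\mathbf B$ the map $\Psi$ is Lipschitz from $h^0$ to $H^0$ and from
$h^\sigma$ to $H^\sigma$, and $H_\e\circ\Psi:h^2\to\R$ has bounded second
differential. Therefore $\zeta=\Pi z$ satisfies
\[
|\dot\zeta-X_\cH(\zeta)|\le CK^{5/2}|z-\Pi z|_2\le\e^A,
\]
and \eqref{lowest} holds on $[0,T)$. By its first inequality and \eqref{tail},
there is $z^\flat(t)\in\cK$ with $|z(t)-z^\flat(t)|_0\le CK^2\e^{12N}$. Hence
$u^\flat=\Psi(z^\flat)$ satisfies
\[
\|u^\flat(t)\|_{s-2}\le R_1,\qquad\|u(t)-u^\flat(t)\|_0\le\e^{11N}.
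\]

\emph{High modes.} Theorem \ref{energy}$(i)$ gives
$\|u(t)-u^\flat(t)\|_{21d}\le C\e^{-N/2}$. By interpolation
\[
\|u(t)-u^\flat(t)\|_{20d}\le C\big(\e^{11N}\big)^{1/21}\big(\e^{-N/2}\big)^{20/21}
=C\e^{N/21}\le\tfrac12 .
\]
Thus \eqref{boot} holds with $R_1+\frac12$ in place of $R_1+1$. By continuity and
Theorem \ref{energy}$(ii)$, the solution exists and satisfies \eqref{boot} on the
whole of $[0,\e^{-N}]$.

Finally set $\tilde\omega_n=\omega_n(I(z^0))$ for $n>K$. By \eqref{lowest} and
\eqref{tail}, the left hand side of \eqref{shadow} is at most
$CK^{\sigma+1}\e\kappa^{-7}\le\e\kappa^{-8}\le\e^{1-\eta}$.
\end{proof}

\section{Conjugations and energy estimates}\label{sec:conj}
In this section we prove Theorem \ref{energy}. The linearization of \eqref{eqF} at
$u$ is $w_t=\cL w$, where
\begin{equation}\label{lin}
\cL=\pa_x\cS,\qquad\cS=-\pa_x\,a\,\pa_x+b,\qquad
a=F_{pp},\quad b=F_{uu}-\pa_x(F_{up}),
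\end{equation}
and $F$ is evaluated at $(x,u,u_x)$. In the first two subsections $a$ and $b$ are
arbitrary smooth real functions of $(t,x)$ with $\frac12\le a\le2$. The norms
$C^l$ are taken in both variables, and no constant depends on the length of the
time interval.

\subsection{Reduction to constant coefficients}
A \emph{formal operator} of order $j\in\Z$ is a series
$\sum_{k\ge0}c_k(t,x)\pa_x^{j-k}$ with smooth real coefficients. With the rule
$\pa_x^jc=\sum_{l\ge0}\binom jl(\pa_x^lc)\pa_x^{j-l}$, these series form an
associative algebra, in which a series is invertible if its leading coefficient
does not vanish (see \cite{Di}). The adjoint is defined by $c^*=c$ and
$\pa_x^*=-\pa_x$. A dot denotes the time derivative of the coefficients.

We call a formal operator \emph{admissible} if, for all $k$ and $l$, the norm
$\|c_k\|_{C^l}$ is bounded in terms of $\|(a,b)\|_{C^{l+2k}}$. In the rule above
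each derivative of a coefficient lowers the order by one. Hence products and
adjoints of admissible operators are admissible, and so are inverses when the
leading coefficient is bounded away from zero.

\begin{proposition}[{\bf Formal Egorov theorem}]\label{egorov}
There is an admissible operator $\cR=\alpha\pa_x+\dots$ of order one, with
$\frac12\le\alpha\le2$, such that $\dot\cR=[\cL,\cR]$.
\end{proposition}
\begin{proof}
{\bf Highest order.} Set
\begin{equation}\label{diffeo}
m(t)=\Big(\int_\T a^{-1/3}dx\Big)^{-3},\qquad
y=\phi(t,x)=\int_0^x\Big(\frac{m(t)}{a(t,x')}\Big)^{1/3}dx' .
\end{equation}
Then $\frac12\le m\le2$ and $\phi(t,\cdot)$ is a diffeomorphism of $\T$. Write
$w=\mathcal T\tilde w:=\phi_x\,\tilde w(t,\phi)$. Since
$w_t=\phi_x\tilde w_t+\pa_x(\phi_t\tilde w)$ and $\pa_x=\phi_x\pa_y$, we get
$(\pa_t-\cL)\mathcal T=\mathcal T(\pa_t-\tilde\cL)$ with
\[
\tilde\cL\tilde w=\pa_y\big[\cS(\phi_x\tilde w)-\phi_t\tilde w\big].
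\]
The operator $\tilde w\mapsto\cS(\phi_x\tilde w)$ is real, of second order and
symmetric for $dy=\phi_xdx$. Its leading term is
$-a\phi_x^3\pa_y^2=-m\pa_y^2$. So it has no term of order one, and
\[
\tilde\cL=\pa_y\big(-m(t)\pa_y^2+\tilde b\big),\qquad\tilde b=\cS(\phi_x)-\phi_t .
\]

{\bf Lower orders.} We look for
\[
\cU=\sum_{k\ge0}p_k(t,y)\pa_y^{-k},\quad p_0=1,\qquad
\mathcal N=-m(t)\pa_y^3+\sum_{k\ge1}\nu_k(t)\pa_y^{2-k},
\]
such that $(\pa_t-\tilde\cL)\cU=\cU(\pa_t-\mathcal N)$, that is,
$\dot\cU+\cU\mathcal N=\tilde\cL\,\cU$. The terms of order $3$ and $2$ agree. With
$p_{-1}=0$, the terms of order $2-k$, for $k\ge1$, give
\[
3m\,\pa_yp_k+\nu_k=-3m\,\pa_y^2p_{k-1}+\tilde b\,p_{k-1}
+(\tilde\cL-\pa_t)p_{k-2}-\sum_{i=1}^{k-1}p_i\nu_{k-i}.
\]
We define $\nu_k(t)$ as the average in $y$ of the right hand side, and $p_k$ as the
periodic solution with zero average. By induction the $C^l$ norms of $p_k$ and
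$\nu_k$ are bounded in terms of $\|(a,b)\|_{C^{l+2k}}$.

Now $\pa_y$ commutes with $\pa_t-\mathcal N$. Hence
$\cR=\mathcal T\cU\pa_y\cU^{-1}\mathcal T^{-1}$ commutes with $\pa_t-\cL$. Here
conjugation by $\mathcal T$ is the isomorphism of algebras which sends $c(t,y)$ to
$c(t,\phi)$ and $\pa_y$ to $\pa_x\circ\phi_x^{-1}$. It preserves admissibility,
and $\alpha=\phi_x^{-1}=(a/m)^{1/3}$.
\end{proof}

\subsection{The Hamiltonian structure}
\begin{lemma}[{\bf Modified energy}]\label{modified}
Let $n>d$. There are real functions $\beta_0,\dots,\beta_d$, with
$\beta_0=\alpha^{2n+1}$ and $\|\beta_k\|_{C^l}$ bounded in terms of
$\|(a,b)\|_{C^{l+4d}}$, such that for
\[
Q=\sum_{k=0}^d(-1)^{n-k}\pa_x^{n-k}\beta_k\,\pa_x^{n-k}
\]
the differential operator $\dot Q+Q\cL+\cL^*Q$ has order at most $2(n-d)$.
\end{lemma}
\begin{proof}
Let $\cQ_1=(-1)^n\pa_x^{-1}\cR^{2n+1}$. We have $\pa_x^{-1}\cL=\cS$ and
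$\cL^*=-\cS\pa_x$. By Proposition \ref{egorov},
\[
\dot\cQ_1=(-1)^n\cS\cR^{2n+1}-\cQ_1\cL=-\cL^*\cQ_1-\cQ_1\cL .
\]
Taking adjoints, the same equation holds for $\cQ=\frac12(\cQ_1+\cQ_1^*)$. This
operator is admissible and symmetric, with leading term
$(-1)^n\alpha^{2n+1}\pa_x^{2n}$.

The leading term of a non-zero symmetric series has even order. Hence
$\cQ-(-1)^n\pa_x^n\beta_0\pa_x^n$ has order at most $2n-2$. Repeating this we
define $\beta_1,\dots,\beta_d$ so that $\cQ-Q$ has order at most $2(n-d)-2$. Only
the first $2d+1$ coefficients of $\cQ$ are used, which gives the bound on
$\beta_k$. Finally $\dot Q+Q\cL+\cL^*Q$ equals the same expression for $Q-\cQ$. It
is symmetric of order at most $2(n-d)+1$, hence of order at most $2(n-d)$.
\end{proof}

The $\beta_k$ depend continuously on finitely many derivatives of $(a,b)$. By
approximation, for $n=21d$ the lemma remains true when $a,b\in C^{3n}$.

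\subsection{Proof of Theorem \ref{energy}}
We write $u^{(i)}=\pa_x^iu$ and take $a,b$ from \eqref{lin}. By the equation a time
derivative costs three space derivatives. Hence $a,b\in C^{63d}$, and
$\|(a,b)\|_{C^{6d+2}}$ is bounded in terms of $\|u\|_{18d+9}\le R_0$.

$(i)$ Let $n=21d$ and
\[
E(t)=\sum_{j=20d}^{n}\int_\T\beta_{n-j}\,(u^{(j)})^2dx .
\]
We have $\|\beta_k\|_{C^{2d+2}}\le C$ and $\beta_0\ge C^{-1}$. By interpolation
$C^{-1}\|u\|_n^2-C\le E\le C\|u\|_n^2$. So it is enough to prove $|\dot E|\le C$.

Write $\pa_x^j\circ\cL=\sum_{i\le j+3}c_{j,i}\pa_x^i$. By the chain rule,
$\pa_x^jX(u)$ is a sum of terms
$g(x,u,\dots,u^{(3)})\prod_lu^{(3+i_l)}$ with $\sum_li_l\le j$. Since
$2(19d-3)>n$, for $j\le n$ it is affine in the variables $u^{(i)}$, $i\ge19d$. As
linearization commutes with $\pa_x$, the coefficient of $u^{(i)}$ is $c_{j,i}$. Thus
\[
\pa_tu^{(j)}=\sum_{i=19d}^{j+3}c_{j,i}u^{(i)}
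+\mathcal E_j(x,u,\dots,u^{(19d-1)}),\qquad20d\le j\le n,
\]
with $\mathcal E_j$ smooth. These $c_{j,i}$ contain at most $2d+3$ derivatives of
$a$ and $b$, so they are bounded in $C^{2d}$. We obtain
$\dot E=\mathsf B(u)+2\sum_j\int\beta_{n-j}u^{(j)}\mathcal E_j\,dx$, where
\[
\mathsf B(w)=\sum_{j=20d}^n\int_\T\Big(\dot\beta_{n-j}(w^{(j)})^2
+2\beta_{n-j}w^{(j)}\sum_{i=19d}^{j+3}c_{j,i}w^{(i)}\Big)dx .
\]
In the term with $\mathcal E_j$ we integrate by parts $j-20d\le d$ times. What
remains is $u^{(20d)}$ multiplied by a function of derivatives of $u$ of order at
most $20d-1$ and of bounded derivatives of $\beta_{n-j}$. This term is bounded.

By repeated integration by parts, $\int g\,w^{(i)}w^{(j)}$ is a linear combination
of the integrals $\int g^{(i+j-2l)}(w^{(l)})^2$ with $\min(i,j)\le l\le(i+j)/2$.
In $\mathsf B$ we have $|i-j|\le2d$. Therefore
\[
\mathsf B(w)=\sum_l\int_\T e_l\,(w^{(l)})^2dx,\qquad\|e_l\|_{L^\infty}\le C .
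\]
On the other hand, $\mathsf B$ differs from the quadratic form of
$\dot Q+Q\cL+\cL^*Q$ only by the terms with $i<19d$, which have order less than
$n+19d=40d$. By Lemma \ref{modified}, the symmetric operator
$\sum_l(-1)^l\pa_x^le_l\pa_x^l$ has order at most $40d$. Hence $e_l=0$ for $l>20d$,
and $|\mathsf B(u)|\le C\|u\|_{20d}^2\le C$.

$(ii)$ Let $20d<n\le k$, and suppose that $u$ is bounded in $H^{n-1}$ on $[0,T)$.
By the same expansion, $v=u^{(n)}\in C^0([0,T);L^2)$ solves
\[
v_t+av_{xxx}+(n+2)a_xv_{xx}=c_{n,n+1}v_x+c_{n,n}v+g,
\]
with $g$ bounded in $L^2$. Set $\tilde v=a^{(n+1)/3}v$. The terms of order three
and two become $a\tilde v_{xxx}+a_x\tilde v_{xx}$. In the variable $y$ of
\eqref{diffeo} this equals $m\tilde v_{yyy}$ up to a term of order one. So
\[
\tilde v_t+m(t)\tilde v_{yyy}=\tilde c_1\tilde v_y+\tilde c_0\tilde v+\tilde g,
\]
where $\tilde c_0,\tilde c_1$ are real and bounded in $C^1_y$, and $\tilde g$ is
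bounded in $L^2$. Mollifiers commute with $\pa_y^3$, so the Friedrichs and Gronwall
lemmata show that $\tilde v$ is bounded in $L^2$ on $[0,T)$. By induction on $n$,
$u$ is bounded in $H^k$, and Theorem \ref{lwp} extends it. \qed

\section{Classes of Hamiltonians and their flows}\label{sec:class}
In this section and the next we fix $N$, $q$ and a cell $\cO$.

\begin{notation}\label{nota}
We set $J=24Nq$ and $A=(J+2)(J+3)$. For $0\le j\le J$ let
\[
\lambda_j=\kappa^{j+1},\qquad r_j=\kappa^{j+2},\qquad
\theta=\e\kappa^{-4},\qquad\gamma=\e\kappa^{-6},
\]
and let $\lambda_\infty=0$. Since $q\ge8$,
\begin{equation}\label{param}
\e=\theta r_0^2,\quad\theta r_{j-1}^2=\gamma r_j^2,\quad\gamma\le\kappa^2,\quad
\gamma^2\le\theta,\quad\lambda_J\le\e^{24N},\quad\e^A\le r_J^{J+3}.
\end{equation}
For $j\in\{0,\dots,J,\infty\}$ we put $w_{j,n}=Rn\max(\rho_n,\lambda_j^{1/2})$ and
\[
\cD_j(c)=\{z\in\C^K:|z_n|\le c\,w_{j,n}\},\qquad
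\cB_j=\{I\in\R^K:0\le I_n\le9w_{j,n}^2\}.
\]
These sets decrease with $j$. Constants $C$ may depend on everything except $\e$.
We write $X\la Y$ if $X\le CK^pY$, where \emph{the exponent $p$ depends only on
$N$, $q$ and the order of the derivatives involved}. In particular $p$ does not
depend on $\delta$, $s$, $f$ or the cell. Only finitely many such inequalities are
used. We take $\delta_0\le1/(32q)$ so small that $K^p\le\kappa^{-1/4}$ for all of
them, and then $\e$ small.
\end{notation}

All the sets $\cD_j(3)$ lie in $\cK'=\{z:|z_n|\le Cn^{-5}\}$, which is a compact
subset of $h^2$ independent of $\e$. By Theorem \ref{birk}$(iii)$, each derivative
of $H^\star$ is bounded on $\cB_0$ uniformly in $\e$.

\subsection{Expansion of the perturbation}
For $\ell\in\Z^K$ let $z^\ell=\prod_nz_n^{\ell_n^+}\bar z_n^{\ell_n^-}$, where
$\ell_n^\pm=\max(\pm\ell_n,0)$. We introduce the weights
\[
W_{j,n}(I)=(I_n+\lambda_j)^{1/2},\qquad W_j^\ell=\prod_nW_{j,n}^{|\ell_n|}.
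\]
Given $\tau_0>0$ and $n_0\ge1$, we define a norm on $\Z^K$ by
\[
[\ell]=\sum_n\tau_n|\ell_n|+\tau_0\Big|\sum_nn\ell_n\Big|,\qquad
\tau_n=\tau_0+\frac1{4q\delta}\log^+\frac n{n_0}.
\]
Since $e^{8q\delta\tau_n}=e^{8q\delta\tau_0}\max(1,n/n_0)^2$, we have
$\sum_\ell e^{-8q\delta[\ell]}\le\prod_n\big(1+2/(e^{8q\delta\tau_n}-1)\big)\le C$.
It follows that, for every $B$,
\begin{equation}\label{count}
\#\{\ell:[\ell]\le B|\log\e|\}\le CK^{8qB},\qquad
\sum_{[\ell]>B|\log\e|}|\ell|_1e^{-[\ell]}\le C\e^{B/2}.
\end{equation}

\begin{lemma}\label{expand}
Let $P(z)=\int_\T f(x,\Psi(z),\pa_x\Psi(z))dx$. There are $\tau_0$ and $n_0$,
independent of $\e$, such that $P=\sum_\ell P_\ell(I)z^\ell$ on $\cD_0(3)$, with
\[
|\pa_I^\alpha P_\ell|\,W_0^\ell\le C_\alpha\lambda_0^{-|\alpha|}e^{-[\ell]}
\qquad\text{on }\cB_0 .
\]
\end{lemma}
\begin{proof}
The function $P(\xi;z)=\int f(x-\xi,\Psi(z),\pa_x\Psi(z))dx$ is real analytic on
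$\T\times h^2$. Regard $z$ and $z'=\bar z$ as independent variables. By
compactness $P(\xi;\cdot)$ has a bounded holomorphic extension to
$|{\rm Im}\,\xi|\le b$ and to the $b$-neighbourhood of $\cK'$ in $h^2\times h^2$,
for some $b>0$.

Fix $I^*\in\cB_0$ and write $W_n=W_{0,n}(I^*)$. For $I\in\C^K$ with
$|I-I^*|\le\lambda_0/2$, consider the set
\[
\Sigma_I=\{(z,z'):\ z_nz_n'=I_n,\quad|z_n|,|z_n'|\le e^{\tau_n}W_n\}.
\]
We claim that each $(z_n,z_n')$ is within $C((e^{\tau_n}-1)W_n+\lambda_0^{1/2})$
of a point $(\hat z,\overline{\hat z})$ with $|\hat z|^2=I_n^*$. This is clear if
$I_n^*\le4\lambda_0$. Otherwise suppose $|z_n|\ge|z'_n|$, so that
$|I_n|^{1/2}\le|z_n|\le e^{\tau_n}W_n$. Take $\hat z$ with the argument of $z_n$,
and use
$z_n'-\overline{\hat z}=\big(I_n-I_n^*+\overline{\hat z}(\hat z-z_n)\big)/z_n$.

As $e^{\tau_n}\le C\kappa^{-1/4}$ for $n\le K$, this distance is at most
$C(e^{\tau_n}-1)n\rho_n+Cn\kappa^{1/4}$. The $h^2$ norm of the second term is
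$O(K^4\kappa^{1/4})=o(1)$. Since $s\ge10+1/\delta$, the $h^2$ norm of the first
term is as small as we wish if $\tau_0\le b$ is small and $n_0$ is large. Thus
$\Sigma_I$ lies in the domain of holomorphy.

When no $I_n$ vanishes, $\Sigma_I$ is a product of annuli, on which $P$ has a
Laurent expansion $\sum P_\ell(I)z^\ell$. We compute $P_\ell$ by Cauchy's formula on
the torus where $|z_n|=e^{\tau_n}W_n$ if $\ell_n\ge0$, and $|z_n'|=e^{\tau_n}W_n$
if $\ell_n<0$. This shows that $P_\ell$ is holomorphic on the whole polydisc
$|I-I^*|\le\lambda_0/2$, with $|P_\ell|\prod_n(e^{\tau_n}W_n)^{|\ell_n|}\le C$.
The same bound holds for the coefficient of $P(\xi;\cdot)$, which by
\eqref{transl} is $e^{2\pi\ii\xi\sum n\ell_n}P_\ell$. We conclude by taking
$\xi=\pm\ii\tau_0$ and using Cauchy's estimates in $I$.
\end{proof}

\subsection{Classes of Hamiltonians}
\begin{definition}[{\bf Hamiltonians at scale $j$}]\label{class}
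Let $0\le j\le J$. A real function $g$ on $\cD_j(3)$, depending on $\e$, belongs to
$\cF_j(M)$ if, for some $B$ depending only on $N$ and $q$,
\[
g=\sum_{[\ell]\le B|\log\e|}g_\ell(I)z^\ell,\qquad
|\pa_I^\alpha g_\ell|\,W_j^\ell\la Mr_j^{-|\alpha|}\quad
\text{on }\cB_j\text{ for all }\alpha,
\]
where $g_\ell\in C^\infty(\cB_j)$ and $g_{-\ell}=\overline{g_\ell}$.
\end{definition}

By \eqref{count} the number of terms is $\la1$, and each index satisfies
\begin{equation}\label{L}
|\ell|_1+\Big|\sum_nn\ell_n\Big|\le L:=C|\log\e| .
\end{equation}
Clearly $\cF_{j-1}(M)\subset\cF_j(M)$. If $g\in\cF_j(M)$, then
$|\nabla g|\la M/r_j$. We use the bracket
$\{g,g'\}=\ii\sum_n(\pa_{z_n}g\,\pa_{\bar z_n}g'-\pa_{\bar z_n}g\,\pa_{z_n}g')$,
which is the derivative of $g$ along $X_{g'}$.

\begin{lemma}[{\bf Poisson brackets}]\label{bracket}
If $g\in\cF_j(M)$ and $g'\in\cF_j(M')$, then $\{g,g'\}\in\cF_j(MM'/r_j)$ and
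$\{I_n,g\}\in\cF_j(M)$.
\end{lemma}
\begin{proof}
The second claim follows from $\{I_n,g\}=-\ii\sum\ell_ng_\ell z^\ell$. For the
first,
\[
\{g_\ell z^\ell,g'_{\ell'}z^{\ell'}\}=g_\ell g'_{\ell'}\{z^\ell,z^{\ell'}\}
+\ii\big(g_\ell\,\ell\cdot\nabla g'_{\ell'}-g'_{\ell'}\,\ell'\cdot\nabla g_\ell\big)
z^\ell z^{\ell'} .
\]
Here $z^\ell z^{\ell'}=I^\nu z^{\ell+\ell'}$, with
$2\nu_n=|\ell_n|+|\ell_n'|-|\ell_n+\ell'_n|$. Moreover $\{z^\ell,z^{\ell'}\}$ is the
sum of the terms $\pm\ii\ell_n\ell_n'I_n^{-1}I^\nu z^{\ell+\ell'}$ over those $n$
with $\nu_n\ge1$. Since $I_n+\lambda_j\ge r_j$, we have
\[
|\pa^\alpha I^\nu|\,W_j^{\ell+\ell'}\la r_j^{-|\alpha|}W_j^\ell W_j^{\ell'},
\]
and the same holds for $I_n^{-1}I^\nu$ with one more factor $r_j^{-1}$. We conclude
by the Leibniz rule and $[\ell+\ell']\le[\ell]+[\ell']$.
\end{proof}

\subsection{Flows}
The first estimate below says that each mode moves by a small fraction of
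\emph{its own} size, even when this size is far below the current scale.

\begin{lemma}[{\bf Hamiltonian flows}]\label{flow}
Let $\chi\in\cF_j(\gamma r_j)$ and $j'\in\{j,\dots,J,\infty\}$. For $|\tau|\le1$,
the flow $\Gamma^\tau$ of $X_\chi$ maps $\cD_{j'}(5/2)$ into $\cD_{j'}(3)$, and on
$\cD_{j'}(5/2)$
\[
|\Gamma^\tau_n(z)-z_n|\la\gamma w_{j',n},\qquad
|I(\Gamma^\tau(z))-I(z)|\la\gamma r_j,\qquad|d\Gamma^\tau(z)v|\le Cr_j^{-1}|v| .
\]
\end{lemma}
\begin{proof}
We first show that $|\pa_{\bar z_n}\chi|\la\gamma w_{j',n}$ on $\cD_{j'}(3)$. Since
$(2L)^{s+1}\le CK$,
\begin{equation}\label{slow}
w_{j',p}\la w_{j',n}\qquad\text{if }\ n,p\le K\ \text{ and }\ p\ge n/(2L).
\end{equation}
The terms $\pa_{I_n}\chi_\ell\,z_nz^\ell$ are $\la\gamma|z_n|$. Consider a non-zero
term $\chi_\ell\,\pa_{\bar z_n}z^\ell$. If $n\le2L$, it is
$\la\gamma r_j/W_{j,n}\le\gamma$, and $1\la w_{j',n}$ by \eqref{slow} with $p=1$.
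Let $n>2L$. By \eqref{L}, the monomial $\pa_{\bar z_n}z^\ell$ has at most $L$
factors, and their indices, taken with signs, add up to at least $n/2$. So one of
them has an index $p\ge n/(2L)$. By \eqref{slow},
\[
|\chi_\ell\,\pa_{\bar z_n}z^\ell|\la\frac{\gamma r_j|z_p|}{W_{j,n}W_{j,p}}
\le\gamma|z_p|\la\gamma w_{j',n}.
\]
This gives the existence of the flow and the first estimate. The second follows
from Lemma \ref{bracket}.

For the third, measure a tangent vector at $z$ by
\[
|v|_z=\max_n\Big(\frac{|v_n|}{W_{j,n}}+\frac{|dI_n(v)|}{r_j}\Big),\qquad
\text{so that}\qquad C^{-1}|v|\le|v|_z\le Cr_j^{-1}|v| .
\]
Differentiating term by term, we find
$|d(\pa_{\bar z_n}\chi)(v)|\la\gamma W_{j,n}|v|_z$ and
$|d\{I_n,\chi\}(v)|\la\gamma r_j|v|_z$. These are the moduli of the derivatives of
$v_n$ and of $dI_n(v)$ along the linearized flow. Moreover $W_{j,n}$ changes by a
factor $1+o(1)$ along the flow. By the Gronwall lemma $|v|_z$ at most doubles.
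\end{proof}

\section{Poincar\'e-Birkhoff normal forms}\label{sec:nf}
We now prove Theorem \ref{low}. Set $h_0(I)=\sum_{n\le K}(2\pi n)^3I_n+H^\star(I)$.
Let $G_0$ be the part of $\e P$ with $[\ell]\le2A|\log\e|$. By Lemma \ref{expand},
\eqref{param} and \eqref{count},
\begin{equation}\label{start}
\cH=h_0+G_0+E_0\ \text{ on }\cD_0(3),\qquad G_0\in\cF_0(\theta r_0^2),\qquad
|\nabla E_0|\le\e^A .
\end{equation}
The \emph{active} modes at scale $j$ are those in
\[
S_j=\{n\le K:\rho_n^2\ge\lambda_j\}.
\]
This is an initial segment of the integers, whose length tends to infinity as
$\e\to0$.

\subsection{Passage from one scale to the next}
\begin{proposition}[{\bf Iterative step}]\label{step}
For $1\le j\le J$ there are a function $h_j\in C^\infty(\cB_j)$, Hamiltonians
$G_j\in\cF_j(\theta r_j^2)$ and $\chi_j\in\cF_j(\gamma r_j)$, and a set
$\Lambda_j\subset\Z^K\setminus\{0\}$, with the following properties.

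$(i)$ $\#\Lambda_j\la1$, and $\sum_{n\notin S_j}|\ell_n|\le3$ for all
$\ell\in\Lambda_j$.

$(ii)$ $|\nabla(h_j-h_0)|\la\theta$, and
$|\pa^\alpha(h_j-h_0)|\la\theta r_j^{2-|\alpha|}$ for $|\alpha|\ge2$.

$(iii)$ If $\Gamma_j$ is the time one flow of $X_{\chi_j}$, then on $\cD_j(5/2)$
\[
(h_{j-1}+G_{j-1})\circ\Gamma_j=h_j+G_j+G_j^{\rm res}+E_j,\qquad|\nabla E_j|\le\e^A .
\]
Setting $\Delta_{j,\ell}=\ell\cdot\nabla h_j$, the function $G_j^{\rm res}$ vanishes
on the open set where $|\Delta_{j,\ell}(I)|>r_j$ for all $\ell\in\Lambda_j$.
\end{proposition}
\begin{proof}
Let $G_{j-1}=\sum g_\ell z^\ell\in\cF_{j-1}(\theta r_{j-1}^2)$, and set
$h_j=h_{j-1}+g_0$. Then $(ii)$ follows by induction. Let $\Lambda_j$ be the set of
non-zero indices in this sum with $\sum_{n\notin S_j}|\ell_n|\le3$. Write
$G_{j-1}=g_0+G'+G''$, where $G'$ collects the indices in $\Lambda_j$. By
\eqref{param}, both $G'$ and $G''$ belong to $\cF_j(\gamma r_j^2)$.

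{\bf Terms with four inactive factors.} If $n\notin S_j$ and $I\in\cB_j$, then
$I_n\la\lambda_j$, so that $W_{j,n}\la\kappa^{1/2}W_{j-1,n}$. We use this for four
inactive factors, and $W_{j,n}\le W_{j-1,n}$ for all the others. We get
$W_j^\ell\la\kappa^2W_{j-1}^\ell$ for the indices of $G''$. Hence
\begin{equation}\label{four}
G''\in\cF_j(\kappa^2\theta r_{j-1}^2)=\cF_j(\theta r_j^2).
\end{equation}

{\bf The homological equation.} Let $\varphi\in C_0^\infty((-1,1))$ be even and
equal to one near $0$. Define
\[
\chi_j=-\ii\sum_{\ell\in\Lambda_j}
\frac{1-\varphi(\Delta_{j,\ell}/r_j)}{\Delta_{j,\ell}}\,g_\ell z^\ell,\qquad
G_j^{\rm res}=\sum_{\ell\in\Lambda_j}\varphi(\Delta_{j,\ell}/r_j)\,g_\ell z^\ell .
\]
Both functions are real. Since $\{h_j,z^\ell\}=-\ii\Delta_{j,\ell}z^\ell$, we have
$\{h_j,\chi_j\}=G_j^{\rm res}-G'$. By $(ii)$,
\begin{equation}\label{div}
|\pa^\alpha\Delta_{j,\ell}|\la r_j^{1-|\alpha|},\qquad|\alpha|\ge1 .
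\end{equation}
The functions $\varphi(t)$ and $(1-\varphi(t))/t$ are bounded together with all
their derivatives. Hence $\chi_j\in\cF_j(\gamma r_j)$ and
$G_j^{\rm res}\in\cF_j(\gamma r_j^2)$.

{\bf The new Hamiltonian.} Let ${\rm ad}\,g=\{g,\chi_j\}$. By Lemma \ref{bracket},
${\rm ad}$ maps $\cF_j(M)$ to $\cF_j(\gamma M)$. Taylor's formula along the flow
gives the identity in $(iii)$ with
\[
G_j=G''+\sum_{k=1}^{qA}{\rm ad}^k\Big(\frac{G'+G''}{k!}
+\frac{G_j^{\rm res}-G'}{(k+1)!}\Big).
\]
This belongs to $\cF_j(\theta r_j^2)$, by \eqref{four} and $\gamma^2\le\theta$. The
remainder $E_j$ is an integral over $\tau\in[0,1]$ of functions in
$\cF_j(\gamma^{qA+2}r_j^2)$ composed with the flow at time $\tau$. By Lemma
\ref{flow}, $|\nabla E_j|\la\gamma^{qA+2}\le\e^{2A}$.
\end{proof}

For $\zeta\in\cD_J(2)$ we set $\zeta^{(0)}=\zeta$ and
$\zeta^{(j)}=\Gamma_j^{-1}(\zeta^{(j-1)})$. By Lemma \ref{flow} these points are
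well defined, lie in $\cD_J(2+o(1))$, and satisfy
\begin{equation}\label{close}
|\zeta_n^{(j)}-\zeta_n|\la\gamma w_{J,n},\qquad
|I(\zeta^{(j)})-I(\zeta^{(J)})|\la\gamma r_j .
\end{equation}
If $\zeta\in\cD_\infty(1)$, the same lemma with $j'=\infty$ gives
\begin{equation}\label{close2}
|\zeta_n^{(j)}-\zeta_n|\la\gamma\rho_n .
\end{equation}

\subsection{Measure estimates}
We define
\[
\cO_\e=\big\{z\in\cO:\ |\Delta_{j,\ell}(I((\Pi z)^{(j)}))|>2r_j\ \text{ for all }
1\le j\le J\text{ and }\ell\in\Lambda_j\big\}.
\]

\begin{lemma}[{\bf Non-resonance conditions}]\label{measure}
For $\e$ small, $\PP(\cO\setminus\cO_\e)\le\kappa^{1/2}$.
\end{lemma}
\begin{proof}
On $\cD_\infty(1)$ the map $\zeta\mapsto\zeta^{(j)}$ is injective and preserves the
Lebesgue measure. By \eqref{close2} it changes $\sum_n|\zeta_n|^2/\rho_n^2$ by
$o(1)$, so it changes the Gaussian density by a factor at most $2$. Moreover, if
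$z\in\cO$ and $\e$ is small, then $I((\Pi z)^{(j)})$ belongs to the convex set
$U\cap\cB_j$. It is therefore enough to prove that, for every $\ell\in\Lambda_j$,
\begin{equation}\label{one}
\PP\big(I(\Pi z)\in U\cap\cB_j,\ |\Delta_{j,\ell}(I(\Pi z))|\le2r_j\big)\le CK\kappa .
\end{equation}
Indeed the sum over $j$ and $\ell$ is then $\la\kappa$. Let $\pi_j$ be the
projection onto the coordinates in $S_j$. Write $\ell'=\pi_j\ell$ and
$\ell''=\ell-\ell'$, so that $|\ell''|_1\le3$.

{\bf Case $\ell'=0$.} By Euler's theorem a sum of two positive cubes is not a
cube. Hence $\sum\ell_nn^3$ is a non-zero integer. This fact is used in the same
way in \cite{KMo}. Since $\nabla H^\star(I^0)\in\ell^2$, Definition \ref{cell} gives
$|\pa_{I_n}H^\star|\le1+o(1)$ on $U$ for $n\notin S_j$. So
$|\Delta_{j,\ell}|\ge(2\pi)^3-4$, and the event in \eqref{one} is empty.

{\bf Case $\ell'\ne0$.} Now $\|\ell'\|\ge1$ and $\|\ell\|\le4\|\ell'\|$. The
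operator $\mathcal C=\cA(I^0)+6\,{\rm Id}$ is compact and symmetric, so that
$\|\mathcal C(1-\pi_j)\|=\|(1-\pi_j)\mathcal C\|=o(1)$. From
\[
\pi_j\cA(I^0)\ell=\cA(I^0)\ell'-(1-\pi_j)\mathcal C\ell'+\pi_j\mathcal C\ell''
\]
we get $\|\pi_j\cA(I^0)\ell\|\ge\frac12c_0\|\ell'\|$. Let $e$ be the unit vector in
the direction of $\pi_j\cA(I^0)\ell$. It is supported in $S_j$. By Definition
\ref{cell} and Proposition \ref{step}$(ii)$, on $U\cap\cB_j$ the Hessian of $h_j$
differs from $\Pi\cA(I^0)\Pi$ by at most $c_0/16$ in norm. Hence
\[
\pa_e\Delta_{j,\ell}\ge\tfrac12c_0\|\ell'\|-\tfrac1{16}c_0\|\ell\|\ge\tfrac14c_0 .
\]
So each line parallel to $e$ meets the set of actions in \eqref{one} in an interval
of length at most $16r_j/c_0$.

The actions $I_1,\dots,I_K$ are independent exponential variables with means
$\rho_n^2$. Let $p$ be their joint density on $\R^K$. Then $\pa_{I_n}p$ is a
measure of total variation $2\rho_n^{-2}$. On a line, the essential supremum of an
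integrable function is at most its variation. Therefore
\[
\int_{e^\perp}\operatorname*{ess\,sup}_{t\in\R}p(y+te)\,dy
\le2\sum_{n\in S_j}|e_n|\rho_n^{-2}\le\frac{2K}{\lambda_j}.
\]
By Fubini the probability in \eqref{one} is at most $CKr_j/\lambda_j=CK\kappa$.
\end{proof}

\subsection{Dynamical consequences}
\begin{proof}[{\bf Proof of Theorem \ref{low}}]
Let $z^0\in\cO_\e$ and let $\zeta$ satisfy \eqref{forced}. Write $Z=\zeta^{(J)}$.
Consider a time interval containing $0$ on which
\begin{equation}\label{boot2}
\zeta(t)\in\cD_J(2),\qquad|\Delta_{j,\ell}(I(\zeta^{(j)}(t)))|>r_j\quad
\text{for all }j\text{ and all }\ell\in\Lambda_j .
\end{equation}
On this interval each $G_j^{\rm res}$ vanishes near $\zeta^{(j)}(t)$. The maps
$\Gamma_j^{-1}$ are symplectic, with differential bounded by $C/r_J$. So
\eqref{start}, Proposition \ref{step}$(iii)$ and \eqref{param} give
\begin{equation}\label{Z}
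|\dot Z-X_{h_J+G_J}(Z)|\le Cr_J^{-J}\e^A\le Cr_J^3 .
\end{equation}
Since $|\{I_n,G_J\}|\la\theta r_J^2$, we deduce that
\begin{equation}\label{act}
|I(Z(t))-I(Z(0))|\le\e^{-N}r_J^2\le\gamma r_J .
\end{equation}

By \eqref{close} and \eqref{act}, the vector $I(\zeta^{(j)}(t))$ moves by
$\la\gamma r_j$. By \eqref{div} and the definition of $\cO_\e$, the divisors in
\eqref{boot2} therefore remain larger than $\frac32r_j$. Next, \eqref{act} gives
\[
\big||Z_n(t)|-|Z_n(0)|\big|\le(\gamma r_J)^{1/2}\le\kappa w_{J,n}.
\]
Together with \eqref{close} and $\zeta(0)\in\cD_J(1)$, this shows that
$\zeta(t)\in\cD_J(3/2)$. Both conditions in \eqref{boot2} are improved, so by
continuity they hold wherever $\zeta$ is defined. Since
$\lambda_J^{1/2}\le\e^{12N}$, this proves the first inequality in \eqref{lowest}.

Finally set $\tilde\omega_n=\pa_{I_n}h_J(I(Z(0)))$, which depends only on $z^0$ and
$\e$. By Proposition \ref{step}$(ii)$, \eqref{close} and
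$\|I(z^0)-I(\Pi z^0)\|\le\e$, we have $|\tilde\omega_n-\omega_n(I(z^0))|\la\gamma$.
By \eqref{Z}, \eqref{act} and $|\nabla G_J|\la\theta r_J$, we have
$|\dot Z_n-\ii\tilde\omega_nZ_n|\le r_J$. Hence
\[
|Z_n(t)-e^{\ii t\tilde\omega_n}Z_n(0)|\le\e^{-N}r_J\le\e .
\]
By \eqref{close} it follows that
$|\zeta_n(t)-e^{\ii t\tilde\omega_n}z_n^0|\la\gamma$. As $\gamma=\e\kappa^{-6}$, this
gives the remaining estimates.
\end{proof}

\end{document}
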